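\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{algo}{Algorithm}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\Ot}{\widetilde O}
\newcommand{\tol}{\mathrm{tol}}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\diag}{diag}

\title{Conjugate gradient acceleration of re-weighted least squares\\ with optimal complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Iteratively Re-weighted Least Squares (IRLS) replaces a non-smooth problem by a sequence of linear systems, which for large structured matrices are solved by the conjugate gradient (CG) method. Experiments suggest that this combination can beat first order methods. We construct a proximal IRLS method for which this is true in the worst case, with all arithmetic counted. Consider $\ell_1$-regularized least squares on an $\ell_1$-ball of radius $R$, for an arbitrary matrix with columns of norm at most $L$. After $T$ matrix-vector products, accelerated first order methods guarantee an error $\Ot(L^2R^2/T^2)$. With diagonally scaled CG our method reaches $\Ot(L^2R^2/T^{9/4})$, deterministically and with nearly linear memory and work per product. With a sampled preconditioner that is carried from one re-weighting to the next it reaches $\Ot(L^2R^2/T^3)$, at the price of $\Ot(T^2)$ more operations per product. We prove that the exponent $3$ is optimal, and we determine the number of products needed for sparse recovery under the Null Space Property. The same algorithm solves zero-sum games to accuracy $\varepsilon$ in deterministic time $\Ot(\cC\varepsilon^{-8/9})$ or in expected time $\Ot(\cC\varepsilon^{-2/3}+\varepsilon^{-2})$, where $\cC$ is the cost of one product. This improves the running time $\Ot(\cC/\varepsilon)$ of Nemirovski and Nesterov.

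\medskip\noindent\textbf{Keywords:} iteratively re-weighted least squares, conjugate gradient method, preconditioning, sparse recovery, matrix games, complexity.
\end{abstract}

\section{Introduction}

\subsection{Iteratively Re-weighted Least Squares and its cost}

An IRLS method alternates between solving a weighted least squares problem and recomputing the weights from the solution. The idea goes back at least to Lawson's work on uniform approximation \cite{Lawson}. It was later taken up in total variation minimization \cite{VO} and in sparse reconstruction \cite{GR}. In compressed sensing one is given $\Phi\in\R^{m\times N}$ and $y\in\R^m$, and one wants either to recover a sparse solution of $\Phi x=y$ or to minimize
\begin{equation}\label{eq:lasso}
F(x)=\tfrac12\|\Phi x-y\|_2^2+\lambda\|x\|_1,\qquad\lambda\ge0 .
\end{equation}

Daubechies, DeVore, Fornasier and G\"unt\"urk \cite{DDFG} proved that IRLS recovers sparse vectors under the Null Space Property. K\"ummerle, Mayrink Verdun and St\"oger \cite{KMS} obtained a global linear rate, with at most $O(N)$ least squares problems for each halving of the error. For general $\ell_1$-minimization, the variant of Ene and Vladu \cite{EV} needs $O(N^{1/3})$ such problems for a fixed relative accuracy. These results count linear systems, whatever their cost.

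Fornasier, Peter, Rauhut and Worm \cite{FPRW} asked about the actual complexity when $\Phi$ has a fast multiplication routine and the systems are solved by CG. They found tolerances that preserve convergence. In their experiments, preconditioned CG-IRLS was faster in high dimension than first order methods such as FISTA \cite{BT}. They proved no bound on the total number of CG steps and no rate for \eqref{eq:lasso}, and they reported that no good preconditioner was found for the re-weighted matrices $\Phi D\Phi^T$.

\subsection{Contribution of this paper}

We show that re-weighted least squares with CG can be made faster than accelerated first order methods, and that it can attain the smallest possible number of products with $\Phi$ and $\Phi^T$.

Recent work has shown that the classical first order rates are not optimal when only queries are counted. Karmarkar, O'Carroll and Sidford reduced the number of products for matrix games from $\Ot(\varepsilon^{-1})$ \cite{Nem,Nes} to $\Ot(\varepsilon^{-8/9})$ \cite{KOS1} and then to $\Ot(\varepsilon^{-2/3})$ \cite{KOS2}. This matches the deterministic lower bound of Kornowski and Shamir \cite{KS}; lower bounds for randomized algorithms are treated in \cite{WF}. Ouyang \cite{Ouyang} obtained the rate $T^{-3}$ for quadratic functions on the $\ell_1$-ball, and \cite{Log,MBGM} treat general smooth functions. Two issues remain:
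\begin{enumerate}
\item These are bounds on queries. Running time and memory are left open in \cite{KOS2}, and \cite{Ouyang} assumes exactly solved subproblems and asks for an efficient method.
\item The $T^{-3}$ rates assume Euclidean smoothness. For \eqref{eq:lasso} they involve the spectral norm of $\Phi$, which is at least about $\sqrt{N/m}$ times the column norm when the columns are normalized.
\end{enumerate}
The work closest to ours is \cite{KOS3}. It addresses the first issue for the separating hyperplane problem, in which one of the two variables lies in a Euclidean ball. It combines ball acceleration \cite{Ball} with subspace embeddings and preconditioned solvers. We claim nothing new for that problem. Our results concern \eqref{eq:lasso} with arbitrary data, sparse recovery, and zero-sum games, where both variables have to be re-weighted.

Let $\cC\ge N+m$ be the cost of a product with $\Phi$ or $\Phi^T$, and let $L$ bound the column norms. The table lists total operation counts without logarithmic factors.
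\begin{center}
\begin{tabular}{|l|c|c|c|}\hline
 & first order & CG & preconditioned CG\\ \hline
\eqref{eq:lasso} on $\|x\|_1\le R$ to accuracy $\delta$; $\kappa=L^2R^2/\delta$ & $\cC\kappa^{1/2}$ & $\cC\kappa^{4/9}$ & $\cC\kappa^{1/3}+\kappa$\\
sparse recovery, per digit; $\chi=\sqrt N L/\sigma_{\min}(\Phi)$ & $\cC\chi$ & $\cC\chi^{8/9}$ & $\cC\chi^{2/3}+\chi^2$\\
zero-sum game with $|\Phi_{ij}|\le1$, accuracy $\varepsilon$ & $\cC\varepsilon^{-1}$ & $\cC\varepsilon^{-8/9}$ & $\cC\varepsilon^{-2/3}+\varepsilon^{-2}$\\ \hline
\end{tabular}
\end{center}
The first order bounds come from \cite{Nem,Nes}, with restarts as in \cite{RBA} for the second row, which assumes the Null Space Property with a fixed constant. Our contributions are
\begin{itemize}
\item the column ``CG'', by a deterministic algorithm with $\Ot(N+m)$ memory;
\item the column ``preconditioned CG'', by a randomized algorithm whose output is always correct;
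\item lower bounds showing that $\kappa^{1/3}$ and $\chi^{2/3}$ products are necessary, also for randomized algorithms.
\end{itemize}
To our knowledge, these are the first improvements in total running time over the first order bounds for methods that use only products. Methods that read single rows or entries of an explicit matrix have different bounds, which can be better for dense matrices \cite{CJJS,CJST}.

Several ingredients are borrowed. Entropic proximal steps with centers on dyadic time scales, and a bisection on the step size, are from \cite{KOS1,KOS2}. The analysis of CG under a trace bound is from \cite{AL,SW}. Column sampling is classical \cite{RV}. Lazy updates of a sampled preconditioner, with its randomness hidden from the iterates, are due to Lee and Sidford \cite{LS}, and hiding by random rounding goes back to \cite{SZ}. We add a bound on the quadratic variation of each weight (Lemma~\ref{lem:var}), and a preconditioner for systems that are re-weighted on both sides (Lemma~\ref{lem:prec}). Together they show that on average only $\Ot(1)$ columns of the preconditioner change per re-weighting.

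Our method is a proximal variant of IRLS, and the theorems do not cover the algorithms of \cite{FPRW} themselves or non-convex penalties. We work over the reals and in exact arithmetic, which matters in particular for Lemma~\ref{lem:cg}(ii). The logarithmic factors are not optimized, and we report no experiments.

\subsection{Outline of the paper}

Section~\ref{sec:def} fixes the notation and recalls two facts on CG and sampling. Section~\ref{sec:main} presents the algorithm for a model problem on the simplex and proves its complexity. Section~\ref{sec:app} derives the three rows of the table, and Section~\ref{sec:low} contains the lower bounds.

\section{Definitions, Notation, and Conjugate Gradient method}\label{sec:def}

We write $\|\cdot\|$ for the Euclidean norm and $\|x\|_W^2=\ip{Wx}{x}$. Scalar functions act on vectors componentwise. We set $\osc v=\max_jv_j-\min_jv_j$, and write $v\equiv v'$ if $v-v'$ is constant. For positive definite matrices, $H\asymp H'$ means $cH\preceq H'\preceq CH$ with absolute constants $c,C>0$. Arithmetic, $\exp$, $\log$, square roots, integer parts and uniform random numbers have unit cost.

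Let $\cP\subset\R^n$ be the probability simplex and $\KL(p,q)=\sum_jp_j\log(p_j/q_j)$. For $p,q\in\cP$ we have the standard inequalities
\begin{equation}\label{eq:basic}
\|p-q\|_1\le2\|\sqrt p-\sqrt q\|,\qquad\|\sqrt p-\sqrt q\|^2\le\KL(p,q),\qquad|\ip v{p-q}|\le\tfrac12\osc(v)\|p-q\|_1 .
\end{equation}

\begin{definition}[Model problem]\label{def:model}
Let $A\in\R^{m\times n}$ have columns of norm at most $L$, let $S=-S^T\in\R^{n\times n}$ have entries bounded by $L_S$ in modulus, and let $b\in\R^n$. Put
\[
f(p)=\tfrac12\|Ap\|^2+\ip bp,\qquad\gap(p)=\max_{u\in\cP}\big[f(p)-f(u)-\ip{Sp}u\big].
\]
Given $b,L,L_S$ and $\delta>0$, the task is to find $p\in\cP$ with $\gap(p)\le\delta$. A \emph{product} is one multiplication of a vector by $A$, $A^T$ or $S$. The matrices are accessed in no other way.
\end{definition}

By Brouwer's theorem there is $p^*\in\cP$ with $\ip{\nabla f(p^*)+Sp^*}{p-p^*}\ge0$ for all $p\in\cP$. Since $-\ip{Sp}{p^*}=\ip{Sp^*}{p-p^*}$, the choice $u=p^*$ gives
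\begin{equation}\label{eq:growth}
\gap(p)\ge\tfrac12\|A(p-p^*)\|^2 .
\end{equation}

\begin{definition}[Null Space Property]
The matrix $\Phi$ has the $(s,\gamma)$-NSP if $\|\eta_I\|_1\le\gamma\|\eta_{I^c}\|_1$ for all $\eta\in\ker\Phi$ and all index sets with $|I|\le s$. We denote by $\sigma_s(x)$ the $\ell_1$-distance from $x$ to the set of $s$-sparse vectors.
\end{definition}

\subsection{Conjugate gradient method (CG)}

Let $H$ and $Z$ be symmetric positive definite. A step of CG for $Hx=v$ with preconditioner $Z$ applies $H$ and $Z$ once and stores $O(1)$ vectors. Started at zero, its relative error in $\|\cdot\|_H$ after $i$ steps is at most the maximum of $|P|$ on the spectrum of $ZH$, for every polynomial $P$ of degree at most $i$ with $P(0)=1$.

\begin{lemma}[see \cite{AL,SW}]\label{lem:cg}
CG reaches relative error $\zeta\in(0,1)$ in
(i) $O(\log(2/\zeta))$ steps if $Z\asymp H^{-1}$, and in
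(ii) $O(k^{1/3}\log(2/\zeta))$ steps if $H\succeq Z^{-1}$ and $\operatorname{tr}(ZH-I)\le2k$, where $k\ge1$.
\end{lemma}
\begin{proof}
For (i) take a Chebyshev polynomial. In (ii), at most $k^{1/3}$ eigenvalues $\lambda_i$ exceed $1+2k^{2/3}$. Multiply the Chebyshev polynomial for $[1,1+2k^{2/3}]$ by $\prod_i(1-x/\lambda_i)$, which is bounded by one on that interval.
\end{proof}

\subsection{Random sampling}

The following standard fact is derived in Appendix~\ref{app}.

\begin{lemma}\label{lem:sample}
Let $F_0\succeq I$ be an $n_0\times n_0$ matrix and $v_j\in\R^{n_0}$. Let $J$ contain each $j$ independently with probability $\pi_j>0$, and assume $\|v_j\|^2\le\beta\pi_j$ whenever $\pi_j<1$. Put $F_1=F_0+\sum_jv_jv_j^T$. With probability at least $1-2n_0e^{-1/(10\beta)}$,
\[
\tfrac12F_1\preceq F_0+\sum_{j\in J}\pi_j^{-1}v_jv_j^T\preceq\tfrac32F_1 .
\]
\end{lemma}

\section{Conjugate gradient acceleration of a proximal IRLS method}\label{sec:main}

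Throughout this section, $k=2^M\ge2$ is the smallest power of two such that
\begin{equation}\label{eq:k}
L/\sqrt\delta+L_S/\delta\le k^{3/2}.
\end{equation}
We put $X=(n+m)k$, and $\Ot$ hides powers of $\log X$. We use four accuracies $X^{-C_1},\dots,X^{-C_4}$. The absolute constants $C_1,\dots,C_4$ are chosen in this order, each sufficiently large. A quantity is \emph{polynomial} if it is at most $X^C$ for an absolute constant $C$ that does not depend on these choices.

\subsection{Proximal Iteratively Re-weighted Least Squares (PIRLS)}\label{sec:pirls}

We first normalize the problem. Adding a constant to $b$, we may assume $\min_jb_j=0$. A minimizer of $u\mapsto f(u)+\ip{Sp}u$ on $\cP$ is supported where the gradient $b+A^TAu+Sp$ is smallest, hence where $b_j\le2(L^2+L_S)$. We delete all other coordinates. This does not change the gap of the remaining points, and we may assume that at least two coordinates remain. Now every $p$ satisfies $\gap(p)\le3(L^2+L_S)\le3k^3\delta$.

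It therefore suffices to halve a bound $\Gamma$ on the gap successively for $\Gamma=2^{3M+2}\delta,\dots,2\delta$. We call each halving a \emph{stage}. Dividing $b$ and $S$ by $\Gamma$ and $A$ by $\sqrt\Gamma$, we may assume within a stage that
\begin{equation}\label{eq:norm}
L+L_S\le k^{3/2},\qquad0\le b_j\le2k^3,\qquad\gap(p^{\rm in})\le1,
\end{equation}
and we look for a point with gap at most $1/2$.

The state after $t$ steps consists of $\theta^t\in\R^m$ and positive vectors $q^{0,t},\dots,q^{M,t}\in\cP$. The current iterate is $p^t=q^{0,t}$, and $q^{\ell,t}$ is a moving average over about $2^\ell$ iterates. For a step size $0\le h\le1/k$ and a positive $p\in\cP$ we define
\begin{gather*}
\theta_h(p)=\frac{\theta^t+hAp}{1+h},\qquad g_h(p)=b+Sp+A^T\theta_h(p),\qquad
\rho_h(p)=\sum_{\ell=0}^M2^{-\ell}\log\frac p{q^{\ell,t}}+hg_h(p),\\
\mu_h(p)=\Big(\|\sqrt p-\sqrt{p^t}\|^2+\|\theta_h(p)-\theta^t\|^2\Big)^{1/2}.
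\end{gather*}
Here $\rho_h$ is the residual of a proximal step and $\mu_h$ is its length. We set
\[
E=(M+1)\log n+2,\qquad\bar T=\lceil4000kE\rceil,\qquad r=\frac1{20\sqrt k},\qquad\tol=X^{-C_1}\le1/\bar T .
\]

\begin{definition}
A step $(h,p)$ is \emph{valid} if $\osc\rho_h(p)\le\tol$. It is \emph{admissible} if in addition $h=1/k$ or $\mu_h(p)\ge r/2$.
\end{definition}

\begin{algo}[One stage of PIRLS]\label{alg:stage}
Set $\theta^0=Ap^{\rm in}$ and $q^{\ell,0}=(1/n,\dots,1/n)$ for all $\ell$. For $t=0,1,\dots$, as long as $\sum_{i<t}h_i<4E$:
\begin{enumerate}
\item Find an admissible step $(h_t,p^{t+1})$.
\item Set $\theta^{t+1}=\theta_{h_t}(p^{t+1})$ and $q^{\ell,t+1}=(1-2^{-\ell})q^{\ell,t}+2^{-\ell}p^{t+1}$.
\end{enumerate}
Return $\bar p=\sum_th_tp^{t+1}/\sum_th_t$.
\end{algo}

By convexity $\|\theta^t\|\le L$ for all $t$, and so $\|g_h(p)\|_\infty\le3k^3$.

\subsection{The algorithm CG-PIRLS}

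We now describe how to find an admissible step. Let $\alpha=\sum_{\ell=0}^M2^{-\ell}\in[1,2]$. For $g\in\R^n$ define $\Pi_h(g)\in\cP$ by $\alpha\log\Pi_h(g)\equiv\sum_\ell2^{-\ell}\log q^{\ell,t}-hg$. For all $g$ and $p$,
\begin{equation}\label{eq:res}
\rho_h(p)\equiv\alpha\log\frac p{\Pi_h(g)}+h\big(g_h(p)-g\big).
\end{equation}
A fixed point $p_h$ of $\Pi_h\circ g_h$, which exists by Brouwer's theorem, thus satisfies $\rho_h(p_h)\equiv0$. We call it the \emph{exact step}. We predict it by the explicit vector
\[
\hat p=\Pi_h(b+Sp^t+A^T\theta^t)
\]
and use the reciprocals of the predicted magnitudes as weights:
\[
W=\diag\big(\alpha/\hat p_1,\dots,\alpha/\hat p_n,(1+h)I_m\big),\qquad D=W^{-1},\qquad B=\begin{pmatrix}S&A^T\\-A&0\end{pmatrix}=-B^T .
\]
Let $\varphi(s)=\log(1+s)$ for $|s|\le1/4$, extended affinely to a $C^1$ function on $\R$. Then $|1-\varphi'|\le1/3$. For $x=(\xi,\vartheta)\in\R^n\times\R^m$ put
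\[
\Psi(x)=\big(\alpha(\xi/\hat p-\varphi(\xi/\hat p)),\,0\big),\qquad c=h\big(S(p^t-\hat p),\,A\hat p-\theta^t\big),\qquad e=(\mathbf 1,0).
\]
If $3/4\le p_h/\hat p\le5/4$, then \eqref{eq:res} shows that $x=(p_h-\hat p,\theta_h(p_h)-\theta^t)$ solves
\begin{equation}\label{eq:fix}
x=\mathcal R\big(c+\Psi(x)\big),
\end{equation}
where $\mathcal Rv$ is the unique $x$ with $(W+hB)x-v\in\R e$ and $\ip ex=0$. Since $(W+hB)(I-hDB)=W+h^2BDB^T$, we have
\begin{equation}\label{eq:R}
\mathcal Rv=y_v-\frac{\ip e{y_v}}{\ip e{y_e}}\,y_e,\qquad y_v=(I-hDB)H^{-1}v,\qquad H=W+h^2BDB^T .
\end{equation}
The systems with matrix $H$ are the weighted least squares problems that we solve by CG. For $S=0$, the matrix $H$ has two diagonal blocks. Up to scalar factors, they are $A^TA$ plus the diagonal matrix of weights, and $A\diag(\hat p)A^T$ plus a multiple of the identity. These correspond to the two kinds of systems studied in \cite{FPRW}.

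\begin{algo}[Trial of a step size $h$]\label{alg:trial}\leavevmode
\begin{enumerate}
\item Compute $\hat p$ and $\Lambda=\{j:\hat p_j/p_j^t\notin[1/2,2]\}$. If $\sum_{j\in\Lambda}\max(\hat p_j,p^t_j)>1/k$, report failure.
\item Starting from $x=0$, repeat $x\leftarrow\mathcal R(c+\Psi(x))$ for $O(\log X)$ iterations. Evaluate $\mathcal R$ by \eqref{eq:R}, with the number of CG steps that Lemma~\ref{lem:cg} prescribes for relative error $X^{-C_4}$.
\item In the randomized variant only, round each coordinate of $x$ down to a grid of mesh $X^{-C_2}$, shifted by a fresh uniform random offset.
\item With $x=(\xi,\vartheta)$, compute $p=\Pi_h\big(b+S(\hat p+\xi)+A^T(\theta^t+\vartheta)\big)$. Return $(h,p)$ if it is valid, and report failure otherwise.
\end{enumerate}
\end{algo}

\begin{algo}[Choice of the step]\label{alg:search}
Try $h=1/k$ and return the result if the trial succeeds. Otherwise put $h_-=0$, $p_-=\Pi_0(0)$ and $h_+=1/k$. While $h_+-h_->\tol$, try the midpoint $h$. On success replace $(h_-,p_-)$ by the result, and on failure replace $h_+$ by $h$. Return $(h_-,p_-)$.
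\end{algo}

Since $\rho_0(\Pi_0(0))\equiv0$, Algorithm~\ref{alg:search} always returns a valid step. We call the combination of Algorithms~\ref{alg:stage}--\ref{alg:search} \emph{CG-PIRLS} if CG is preconditioned by the diagonal matrix $D$. The randomized variant \emph{PCG-PIRLS} uses the following preconditioner instead.

\paragraph{Reference weights.} We keep a vector $d\in\R^n$, initially equal to $p^0$. After each step we reset $d_j=p_j^{t+1}$ for those $j$ with $p_j^{t+1}/d_j\notin[1/2,2]$. In a trial that passes the test in step~1, we temporarily set $d_j=\hat p_j$ for $j\in\Lambda$, and restore $d$ afterwards. During step~2 we therefore have
\begin{equation}\label{eq:d}
1/4\le\hat p_j/d_j\le4,\qquad\textstyle\sum_jd_j\le4 .
\end{equation}

\paragraph{Samples.} Let $K=C_5k\log X$ with a large absolute constant $C_5$. At the start of the stage we draw independent uniform variables $U_j^i\in[0,1]$, for $i=1,2$ and $j\le n$. They are not drawn again during the stage. Put
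\[
J_i=\{j:U_j^i\le Kd_j\},\qquad d_j^{(i)}=\max(d_j,1/K)\,\mathbf 1_{j\in J_i},\qquad D_0=\diag(d,I_m),\quad D_i=\diag(d^{(i)},I_m).
\]
Thus $d_j^{(i)}=d_j/\pi_j$ on $J_i$, where $\pi_j=\min(1,Kd_j)$.

\paragraph{The preconditioner.} Let $\bar h$ be the smallest of the $M+1$ numbers $2^{-\ell}/k$, $0\le\ell\le M$, with $\bar h\ge h$. Define
\begin{gather*}
Y=\bar hBD_1^{1/2},\qquad H_2=I+Y^TD_0Y,\qquad H_3=I+Y^TD_2Y,\\
P=\sum_{i=0}^{2M-1}\big(I-\tfrac12H_3^{-1}H_2\big)^i\,\tfrac12H_3^{-1},\qquad Z=D_0-D_0YPY^TD_0 .
\end{gather*}
CG is preconditioned by $Z$. None of these matrices is formed. We only store, for each possible value of $\bar h$, the inverse of
\begin{equation}\label{eq:core}
\mathcal K=\begin{pmatrix}W_1+\bar h^2(A^TA)_{J_1J_1}&-\bar hS_{J_1J_2}\\-\bar hS_{J_2J_1}&W_2+\bar h^2(A^TA)_{J_2J_2}\end{pmatrix},\qquad W_i=\diag\big(1/d_j^{(i)}\big)_{j\in J_i}.
\end{equation}
A stage is abandoned and repeated with fresh randomness if CG breaks down or if the stage exceeds the budget specified in Section~\ref{sec:proof}.

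\subsection{Convergence results}

The two main results of the paper are the following.

\begin{theorem}\label{thm:det}
CG-PIRLS is deterministic and returns $p\in\cP$ with $\gap(p)\le\delta$. It uses $\Ot(k^{4/3})$ products, $\Ot(k^{4/3}(n+m))$ further operations and $\Ot(n+m)$ memory.
\end{theorem}

\begin{theorem}\label{thm:rand}
PCG-PIRLS always returns $p\in\cP$ with $\gap(p)\le\delta$. In expectation it uses $\Ot(k)$ products and $\Ot(k(n+m)+k^3)$ further operations. It needs $\Ot(n+m+k^2)$ memory.
\end{theorem}

Both variants make $\Ot(k)$ re-weightings. The first spends $\Ot(k^{1/3})$ CG steps on each, and the second only $\Ot(1)$. We prove the theorems through lemmas on the outer iteration, the inner iteration and the preconditioner. All of them refer to one stage, normalized as in \eqref{eq:norm}.

\subsubsection{Preliminary results concerning the outer iteration}

We measure the movement in step $t$ by
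\[
\Delta_t=\sum_{\ell=0}^M2^{-\ell}\|\sqrt{p^{t+1}}-\sqrt{q^{\ell,t}}\|^2+\tfrac12\|\theta^{t+1}-\theta^t\|^2 .
\]

\begin{lemma}\label{lem:outer}
For any $T\le\bar T$ valid steps we have $\sum_{t<T}\Delta_t\le E$. If moreover $\sum_{t<T}h_t\ge4E$, then $\gap(\bar p)\le1/2$. If all steps are admissible, Algorithm~\ref{alg:stage} stops after fewer than $\bar T$ steps.
\end{lemma}
\begin{proof}
For $z=(p,\theta)$ let $G(z)=(b+Sp+A^T\theta,\theta-Ap)$, and write $z^t=(p^t,\theta^t)$. Fix $u\in\cP$ and $v\in\R^m$. We use the identity
\[
\ip{\log(p/q)}{p-u}=\KL(u,p)+\KL(p,q)-\KL(u,q)
\]
and the convexity of $\KL(u,\cdot)$, which gives
\[
2^{-\ell}\big[\KL(u,q^{\ell,t})-\KL(u,p^{t+1})\big]\le\KL(u,q^{\ell,t})-\KL(u,q^{\ell,t+1}).
\]
Validity and \eqref{eq:basic} imply $\ip{\rho_{h_t}(p^{t+1})}{p^{t+1}-u}\le\tol$. Hence
\[
h_t\ip{g_{h_t}(p^{t+1})}{p^{t+1}-u}\le\tol+\sum_\ell\big[\KL(u,q^{\ell,t})-\KL(u,q^{\ell,t+1})-2^{-\ell}\KL(p^{t+1},q^{\ell,t})\big].
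\]
From $h_t(\theta^{t+1}-Ap^{t+1})=\theta^t-\theta^{t+1}$ we get
\[
2h_t\ip{\theta^{t+1}-Ap^{t+1}}{\theta^{t+1}-v}=\|v-\theta^t\|^2-\|v-\theta^{t+1}\|^2-\|\theta^{t+1}-\theta^t\|^2 .
\]
We sum over $t$ and use \eqref{eq:basic}, $\KL(u,q^{\ell,0})\le\log n$ and $T\,\tol\le1$. This yields
\begin{equation}\label{eq:energy}
\sum_{t<T}h_t\ip{G(z^{t+1})}{z^{t+1}-(u,v)}+\sum_{t<T}\Delta_t\le E-1+\tfrac12\|v-\theta^0\|^2 .
\end{equation}
Take $(u,v)=z^*=(p^*,Ap^*)$. As $G$ is monotone, $\ip{G(z)}{z-z^*}\ge\ip{G(z^*)}{z-z^*}\ge0$. Moreover $\frac12\|Ap^*-\theta^0\|^2\le1$ by \eqref{eq:growth}. This proves the first claim.

For arbitrary $(u,v)$, the inequality $\|\theta\|^2-\ip\theta{Au+v}\ge-\frac12\|Au\|^2-\frac12\|v\|^2$ gives
\[
\ip{G(z)}{z-(u,v)}\ge\ip bp+\ip{Ap}v-\tfrac12\|v\|^2-f(u)-\ip{Sp}u .
\]
The right-hand side is affine in $p$. Insert it into \eqref{eq:energy} with $v=A\bar p$, and maximize over $u$. By \eqref{eq:growth} we have $\frac12\|A\bar p-\theta^0\|^2\le2\gap(\bar p)+2$. Therefore $4E\gap(\bar p)\le E+1+2\gap(\bar p)$, and $E\ge2$ gives $\gap(\bar p)\le1/2$.

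Finally, at most $4kE+1$ steps have $h_t=1/k$. Every other admissible step has $\Delta_t\ge r^2/8=1/(3200k)$, so there are at most $3200kE$ of these among the first $\bar T$ steps. The total is less than $\bar T$.
\end{proof}

A bound on consecutive differences alone would allow the weights to oscillate many times. The next lemma shows that the moving averages prevent this. For a real sequence $a=(a_t)_{t\le T}$ define the seminorm
\[
V(a)=\sup_{t_0<t_1<\cdots}\Big(\sum_i(a_{t_{i+1}}-a_{t_i})^2\Big)^{1/2}.
\]

\begin{lemma}\label{lem:var}
For any $T\le\bar T$ valid steps, $\displaystyle\sum_{j=1}^nV\Big(\big(\sqrt{p_j^t}\big)_t\Big)^2\le(M+1)(4E+2\bar T/k)=\Ot(1)$.
\end{lemma}
\begin{proof}
If $a\ge0$, then $V(a)^2\le\sum_t|a_{t+1}^2-a_t^2|$. If also $a_0=0$, this sum is at most twice the sum of the positive increments of $a^2$.

For $s,s'>0$ let $\psi_\pm(s,s')=\big(\pm(\sqrt s-\sqrt{s'})\big)_+^2$. These functions are jointly convex, because $\psi_+(s,s')=\sup_{0\le\beta<1}[\beta s-\beta s'/(1-\beta)]$. Fix a coordinate $j$, which we omit from the notation, and let $\ell<M$. The update rule is the convex combination
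\[
(q^{\ell,t+1},q^{\ell+1,t+1})=(1-2^{-\ell})(q^{\ell,t},q^{\ell+1,t})+2^{-\ell-1}(p^{t+1},q^{\ell+1,t})+2^{-\ell-1}(p^{t+1},p^{t+1}).
\]
So $\psi_\pm(q^{\ell,t},q^{\ell+1,t})$ starts at zero and increases in step $t$ by at most $2^{-\ell-1}\psi_\pm(p^{t+1},q^{\ell+1,t})$. We apply the first paragraph to the positive and the negative part of $\sqrt{q^{\ell}}-\sqrt{q^{\ell+1}}$ and obtain
\[
V\big(\sqrt{q^\ell}-\sqrt{q^{\ell+1}}\big)^2\le4\sum_t2^{-\ell-1}\big(\sqrt{p^{t+1}}-\sqrt{q^{\ell+1,t}}\big)^2 .
\]
Summed over $\ell<M$ and $j$, this is at most $4E$ by Lemma~\ref{lem:outer}. For the slowest average we have $V(\sqrt{q^M})^2\le\sum_t|p^{t+1}-q^{M,t}|/k$, whose sum over $j$ is at most $2\bar T/k$. The claim follows from the Cauchy--Schwarz inequality and
$\sqrt{p^t}=\sum_{\ell<M}(\sqrt{q^{\ell,t}}-\sqrt{q^{\ell+1,t}})+\sqrt{q^{M,t}}$.
\end{proof}

\subsubsection{The inner iteration}

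Put $\tilde B=hD^{1/2}BD^{1/2}$. The first $n$ diagonal entries of $D$ sum to at most one, and the others are at most one. Hence
\begin{equation}\label{eq:trace}
D^{1/2}HD^{1/2}=I+\tilde B\tilde B^T,\qquad\operatorname{tr}\tilde B\tilde B^T\le h^2(L_S^2+2L^2)\le2h^2k^3\le2k .
\end{equation}

\begin{lemma}\label{lem:inner}
Equation \eqref{eq:fix} has a unique solution $x^\sharp$. If the CG runs reach relative error $X^{-C_4}$, then step~2 of Algorithm~\ref{alg:trial} ends with $\|x-x^\sharp\|\le X^{-C_3}$.
\end{lemma}
\begin{proof}
As $B$ is skew, $\|\mathcal Rv\|_W^2=\ip v{\mathcal Rv}$, so $\|\mathcal Rv\|_W\le\|v\|_D$. Also $\Psi(0)=0$ and $\|\Psi(x)-\Psi(x')\|_D\le\frac13\|x-x'\|_W$. Thus the map in \eqref{eq:fix} is a contraction with factor $1/3$. Since $\|c\|_D\le2\sqrt k$, its fixed point satisfies $\|x^\sharp\|_W\le3\sqrt k$.

We have $\|(I-hDB)w\|_W=\|w\|_H$ for all $w$, and $\|H^{-1}v\|_H\le\|v\|_D$. So $\|y_v\|_W\le\|v\|_D$, and CG produces $y_v$ with error at most $X^{-C_4}\|v\|_D$ in $\|\cdot\|_W$. Moreover $\|e\|_D^2=1/\alpha\in[1/2,1]$, and \eqref{eq:trace} gives $\ip e{y_e}=\|y_e\|_W^2=\ip e{H^{-1}e}\ge1/(2+4k)$. Hence \eqref{eq:R} produces $\mathcal Rv$ with error at most $\zeta\|v\|_D$, where $\zeta$ is a polynomial multiple of $X^{-C_4}$. One iteration therefore turns an error $\epsilon$ into an error of at most $\epsilon/2+3\sqrt k\,\zeta$. Since $W\succeq I$, the claim follows.
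\end{proof}

We call a trial \emph{accurate} if it ends in step~1, or if step~2 ends within $X^{-C_3}$ of $x^\sharp$.

\begin{lemma}\label{lem:search}
An accurate trial succeeds whenever $\mu_h(p_h)\le r$. If all its trials are accurate, Algorithm~\ref{alg:search} returns an admissible step after $O(\log X)$ trials.
\end{lemma}
\begin{proof}
Let $\mu_h(p_h)\le r$. By \eqref{eq:basic} and \eqref{eq:norm},
\[
h\|g_h(p_h)-(b+Sp^t+A^T\theta^t)\|_\infty\le2h(L_S+L)r\le1/10 .
\]
So \eqref{eq:res} gives $\osc\log(p_h/\hat p)\le1/5$. Both vectors lie in $\cP$, hence $|\log(p_h/\hat p)|\le1/5$ and $4/5\le p_h/\hat p\le5/4$. For $j\in\Lambda$ this implies
$\max(\hat p_j,p_j^t)\le30\big(\sqrt{p_{h,j}}-\sqrt{p_j^t}\big)^2$, because $(\sqrt{4/5}-\sqrt{1/2})^2$ and $(1-\sqrt{5/8})^2$ both exceed $1/30$. As $30r^2<1/k$, the test in step~1 is passed.

Furthermore $x^\sharp=(p_h-\hat p,\theta_h(p_h)-\theta^t)$ by uniqueness. The argument $g$ of $\Pi_h$ in step~4 thus differs from $g_h(p_h)$ by a polynomial multiple of $X^{-C_2}$ in the maximum norm. The same type of bound holds for $\log(p/p_h)$, hence for $g_h(p)-g$. By \eqref{eq:res}, $\rho_h(p)\equiv h(g_h(p)-g)$. For large $C_2$ the step is valid.

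For the second claim we may assume that the first trial fails. At the end, the trial at $h_+$ has failed, so $\mu_{h_+}(p_{h_+})>r$. The map $g_h$ is monotone. For every positive $p\in\cP$, \eqref{eq:basic} therefore gives
\[
2\|\sqrt p-\sqrt{p_h}\|^2\le\ip{\log(p/p_h)}{p-p_h}\le\ip{\rho_h(p)}{p-p_h}\le\osc(\rho_h(p))\,\|\sqrt p-\sqrt{p_h}\| .
\]
As functions of $h$, the vector $\theta_h(p)$ is $2L$-Lipschitz, and $hg_h(p)$ is $5k^3$-Lipschitz in the maximum norm. Hence $\osc\rho_{h_+}(p_-)\le11k^3\tol$ and $\|\sqrt{p_-}-\sqrt{p_{h_+}}\|\le6k^3\tol$. It follows that $\mu_{h_-}(p_-)$ differs from $\mu_{h_+}(p_{h_+})$ by a polynomial multiple of $\tol$. For large $C_1$ this is at most $r/2$.
\end{proof}

\subsubsection{The preconditioner}

\begin{lemma}\label{lem:prec}
Fix $h$, $\hat p$ and $d$ satisfying \eqref{eq:d}, independently of the variables $U^i_j$. With probability at least $1-8X^{1-C_5/70}$ we have $|J_1|,|J_2|\le7K$ and $Z\asymp H^{-1}$. In this case, given $\mathcal K^{-1}$, one application of $Z$ costs $O(M)$ products and $O(M(n+m+K^2))$ further operations.
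\end{lemma}
\begin{proof}
We apply Lemma~\ref{lem:sample} four times, with $\beta=7k/K$. In dimension one, with $F_0=1$ and $v_j=\sqrt{d_j}$, it gives $\sum_jd_j^{(i)}\le7$ for $i=1,2$. In particular $|J_i|\le7K$.

Let $H_0=D_0^{-1}+\bar h^2BD_0B^T$. By \eqref{eq:d} we have $D\asymp D_0$. If $h\ge k^{-2}$, then $h\le\bar h\le2h$. If $h<k^{-2}$, then \eqref{eq:trace} shows that $H$ and $H_0$ are both comparable to $W$. In either case $H\asymp H_0$.

Let $e_j$ be the unit vectors, and take $v_j=\bar h\sqrt{d_j}\,D_0^{1/2}Be_j$ for $j\le n$. The identity and the terms from the last $m$ columns of $B$ go into $F_0$. Since $\|v_j\|^2\le d_j\bar h^2(4L_S^2+L^2)\le4kd_j$, the lemma gives
\[
H_1:=D_0^{-1}+YY^T\asymp H_0 .
\]
Next condition on the first sample and take $v_j=\sqrt{d_j}\,Y^Te_j$. Now $\|v_j\|^2\le d_j\bar h^2(7L_S^2+L^2)\le7kd_j$, and the lemma gives $\frac12H_2\preceq H_3\preceq\frac32H_2$.

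The spectrum of $\frac12H_3^{-1}H_2$ thus lies in $[1/3,1]$. Therefore $P=\big(I-(I-\frac12H_3^{-1}H_2)^{2M}\big)H_2^{-1}$ is symmetric, with $(1-1/k)H_2^{-1}\preceq P\preceq H_2^{-1}$. The Woodbury formula reads $H_1^{-1}=D_0-D_0YH_2^{-1}Y^TD_0$. Consequently
\[
H_1^{-1}\preceq Z\preceq H_1^{-1}+D_0/k .
\]
By \eqref{eq:trace}, $H_1\preceq CkD_0^{-1}$ with an absolute constant $C$, so $D_0/k\preceq CH_1^{-1}$. This proves $Z\asymp H^{-1}$.

It remains to solve $H_3x=v$, where $v=(v',v'')\in\R^n\times\R^m$. For $j\le n$ outside $J_1$ we have $x_j=v_j$. Write $D_1^{1/2}x=(a,\vartheta)$ and $D_2Yx=(a',\vartheta')$, so that $a$ is supported on $J_1$ and $a'$ on $J_2$. The last $m$ rows of $H_3x=v$ and of $D_2Yx$ give $\vartheta=v''-\bar hAa'$ and $\vartheta'=-\bar hAa$. Inserting these into the other rows gives
\[
\mathcal K\binom{a_{J_1}}{a'_{J_2}}=\binom{W_1^{1/2}v'_{J_1}}{\bar h(A^Tv'')_{J_2}} .
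\]
So $H_3^{-1}$ is applied with two products and $O(n+m+K^2)$ operations, and $Z$ with $O(M)$ times as much.
\end{proof}

Say that a change of a reference weight $d_j$ has \emph{mass} equal to the larger of its old and new values. The initialization counts as a change from zero.

\begin{lemma}\label{lem:mass}
In a run of at most $\bar T$ steps, the total mass of all changes of $d$ is bounded by a deterministic quantity $\mathfrak m=\Ot(1)$.
\end{lemma}
\begin{proof}
The initialization has mass one. A reset from $s$ to $s'$ has $s'/s\notin[1/2,2]$, so its mass is at most $12(\sqrt s-\sqrt{s'})^2$. The successive permanent values of $d_j$ form a subsequence of $(p_j^t)_t$. By Lemma~\ref{lem:var}, all resets together have mass $\Ot(1)$. The test in step~1 bounds the mass of the temporary changes in one trial, with their reversal, by $4/k$. There are $O(\bar T\log X)=\Ot(k)$ trials.
\end{proof}

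\subsubsection{Proof of the complexity bounds}\label{sec:proof}

There are $3M+2$ stages, so it suffices to treat one of them.

\begin{proof}[Proof of Theorem~\ref{thm:det}]
By \eqref{eq:trace} and Lemma~\ref{lem:cg}(ii) with $Z=D$, each CG run reaches the required accuracy in $\Ot(k^{1/3})$ steps. Each step costs $O(1)$ products and $O(n+m)$ operations. By Lemmas~\ref{lem:inner} and~\ref{lem:search}, all steps of Algorithm~\ref{alg:stage} are admissible. By Lemma~\ref{lem:outer}, the stage halves the gap within $\bar T=\Ot(k)$ steps, each with $O(\log^2X)$ CG runs. Only $O(M)$ vectors are stored.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rand}]
Lemma~\ref{lem:prec} requires weights that are independent of the samples, and this is the purpose of the rounding. Define the \emph{ideal run} as the run with the same grid offsets in which step~2 of every trial returns $x^\sharp$ exactly. It is a function of the offsets alone. Its trials are accurate, so it stops in fewer than $\bar T$ steps and contains polynomially many trials. Consider three events for the ideal run.
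\begin{enumerate}
\item[(a)] In no trial is a coordinate of $x^\sharp$ within $X^{-C_3}$ of its grid. The offsets are fresh, so this fails with probability at most $2(n+m)X^{C_2-C_3}$ per trial. For large $C_3$ the total failure probability is at most $1/8$.
\item[(b)] The conclusion of Lemma~\ref{lem:prec} holds in every trial that reaches step~2. Conditioning on the offsets and taking a union bound, this fails with probability at most $1/8$ for large $C_5$.
\item[(c)] The entries of $d^{(1)}$ and $d^{(2)}$ change at most $8K\mathfrak m$ times in total. A change of $d_j$ with mass $s$ affects $d_j^{(i)}$ only if $U_j^i\le Ks$. By Lemma~\ref{lem:mass}, the expected number of changes is at most $2K\mathfrak m$. So this fails with probability at most $1/4$.
\end{enumerate}
With probability at least $1/2$ all three hold. In that case the actual run equals the ideal run, by induction over the trials. Indeed, if they agree before a trial, then (b) and Lemmas~\ref{lem:cg}(i) and~\ref{lem:inner} show that the trial is accurate with $O(\log X)$ CG steps per system. By (a), both runs then obtain the same rounded vector.

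We count the cost on this event. The $\Ot(k)$ trials need $\Ot(k)$ products and $\Ot(k(n+m+k^2))$ operations, by Lemma~\ref{lem:prec}. Before step~2 of each trial we bring the stored inverses up to date. We first delete the rows and columns of all indices whose sampled weight has changed, and then append those whose new sampled weight is nonzero. The off-diagonal blocks of \eqref{eq:core} form a skew matrix. So for any index sets and positive weights, $\mathcal K$ has a positive definite symmetric part and is invertible. Each deletion or addition is therefore a bordering update of cost $O(K^2)$ per stored inverse. An addition also needs the vectors $Se_j$ and $A^TAe_j$, which cost three products. By (c), all updates together cost $\Ot(k)$ products and $\Ot(k^3)$ operations. The inverses occupy $\Ot(k^2)$ memory.

The budget of an attempt is $\bar T$ steps, sample sizes $7K$, and $8K\mathfrak m$ changes of sampled weights. Every attempt thus obeys the above cost bounds, and it finishes with probability at least $1/2$. All steps of any attempt are valid. By Lemma~\ref{lem:outer}, every attempt that finishes returns a point with gap at most $1/2$.
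\end{proof}

\section{Conjugate gradient acceleration for $\ell_1$-regularization, sparse recovery, and games}\label{sec:app}

Here a product means a multiplication by $\Phi$ or $\Phi^T$, at cost $\cC\ge N+m$. We state the three consequences first.

\begin{theorem}\label{thm:lasso}
Let $\Phi\in\R^{m\times N}$ have columns of norm at most $L$, let $y\in\R^m$, $\lambda\ge0$ and $R,\delta>0$, and assume $\kappa=L^2R^2/\delta\ge1$. A vector $x$ with $\|x\|_1\le R$ and $F(x)\le\min_{\|z\|_1\le R}F(z)+\delta$ can be computed
\begin{enumerate}
\item[(i)] deterministically, with $\Ot(\cC\kappa^{4/9})$ operations and $\Ot(N+m)$ memory;
\item[(ii)] with $\Ot(\kappa^{1/3})$ products and $\Ot(\cC\kappa^{1/3}+\kappa)$ operations in expectation, and $\Ot(N+m+\kappa^{2/3})$ memory.
\end{enumerate}
\end{theorem}

The unconstrained problem \eqref{eq:lasso} is covered by any $R$ that bounds the $\ell_1$-norm of a minimizer. For given $R$, the cost does not depend on $\lambda$ or $y$.

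\begin{theorem}\label{thm:nsp}
Let $\Phi$ have rank $m$, columns of norm at most $L$, and the $(2s,\gamma)$-NSP with $\gamma<1$. Put $c_\gamma=\frac{1+\gamma}{1-\gamma}$, and let $\chi\ge\sqrt NL/\sigma_{\min}(\Phi)$. Given these parameters, $y=\Phi x^*$ and $R_0\ge\|x^*\|_1$, one can compute $s$-sparse vectors $x^1,x^2,\dots$ with
\[
\|x^i-x^*\|_1\le\max\{2^{-i}R_0,\ 100\,c_\gamma\sigma_s(x^*)\},
\]
each at the cost stated in Theorem~\ref{thm:lasso} for $\kappa=512c_\gamma^2\chi^2$.
\end{theorem}

\begin{remark}\label{rem:dct}
If $x^*$ is $s$-sparse, it has minimal $\ell_1$-norm among the solutions of $\Phi x=y$. Then $R_0=\chi\|y\|/L$ satisfies $\|x^*\|_1\le R_0\le\chi\|x^*\|_1$. If $\Phi$ consists of $m$ rows of the orthogonal cosine transform, as in the experiments of \cite{FPRW}, we may take $\chi=\sqrt{2m}$. For fixed $\gamma$, each halving of the error then costs $\Ot(m^{1/3})$ fast transforms and $\Ot(Nm^{1/3})$ operations in total. Only the NSP is used here. Under the stronger restricted isometry property, thresholding methods are faster \cite{FR}.
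\end{remark}

\begin{theorem}\label{thm:game}
Let $|\Phi_{ij}|\le1$ and $0<\varepsilon<1$. Probability vectors $\bar x\in\R^N$ and $\bar w\in\R^m$ with
$\max_i(\Phi\bar x)_i-\min_j(\Phi^T\bar w)_j\le\varepsilon$ can be computed
\begin{enumerate}
\item[(i)] deterministically, with $\Ot(\cC\varepsilon^{-8/9})$ operations and $\Ot(N+m)$ memory;
\item[(ii)] with $\Ot(\varepsilon^{-2/3})$ products and $\Ot(\cC\varepsilon^{-2/3}+\varepsilon^{-2})$ operations in expectation, and $\Ot(N+m+\varepsilon^{-4/3})$ memory.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:lasso}]
Let $n=2N+1$, write $p=(p^+,p^-,p_n)$, and put $x=R(p^+-p^-)$. Choose $S=0$,
\[
A=R\,(\Phi,-\Phi,0),\qquad b=R\,(\lambda\mathbf 1-\Phi^Ty,\ \lambda\mathbf 1+\Phi^Ty,\ 0).
\]
Then $F(x)\le f(p)+\frac12\|y\|^2$, with equality if $p^+$ and $p^-$ have disjoint supports. Every point of the $\ell_1$-ball has such a representation. So the error in $F$ is at most $f(p)-\min_\cP f=\gap(p)$. By \eqref{eq:k} we have $k=O(\kappa^{1/3})$, and Theorems~\ref{thm:det} and~\ref{thm:rand} apply.
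\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nsp}]
Put $\omega=\chi/L$ and $\sigma=\sigma_s(x^*)$. Every $v$ is the sum of a kernel vector and a vector of $\ell_1$-norm at most $\omega\|\Phi v\|$. Hence $\|v_I\|_1\le\gamma\|v_{I^c}\|_1+\omega\|\Phi v\|$ for $|I|\le2s$. By \cite[Theorem 4.20]{FR}, this robust NSP implies for all $z,z'$ that
\begin{equation}\label{eq:robust}
\|z-z'\|_1\le c_\gamma\big(\|z\|_1-\|z'\|_1+2\sigma_{2s}(z')+2\omega\|\Phi(z-z')\|\big).
\end{equation}
Let $x^0=0$ and $R_i=2^{-i}R_0$. Apply Theorem~\ref{thm:lasso} to the data $y-\Phi x^i$ with
\[
R=R_i,\qquad\lambda=\frac{R_i}{32c_\gamma\omega^2},\qquad\delta=\frac{\lambda R_i}{16c_\gamma},
\]
so that $\kappa=512c_\gamma^2\chi^2$. Call the result $z$, and let $x^{i+1}$ keep the $s$ largest entries of $x^i+z$ in modulus.

Assume that $z'=x^*-x^i$ satisfies $\|z'\|_1\le R_i$, and put $a=\|\Phi(z-z')\|$. Then $\frac12a^2+\lambda(\|z\|_1-\|z'\|_1)\le\delta$ and $\sigma_{2s}(z')\le\sigma$. Since $2\omega a-a^2/(2\lambda)\le2\omega^2\lambda$, inequality \eqref{eq:robust} gives $\|z-z'\|_1\le R_i/8+2c_\gamma\sigma$. Hence
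\[
\|x^{i+1}-x^*\|_1\le2\|z-z'\|_1+\sigma\le R_i/4+5c_\gamma\sigma .
\]
This is at most $R_{i+1}$ as long as $R_i\ge20c_\gamma\sigma$. If $i_0$ is the first index where that condition fails, then $\|x^{i_0}-x^*\|_1\le R_{i_0}$. We always have $\|x^{i+1}-x^i\|_1\le2\|z\|_1\le2R_i$. So all later errors are at most $5R_{i_0}\le100c_\gamma\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:game}]
Let $\delta=\varepsilon/5$, $n=N+m$, $b=0$, and
\[
S=\begin{pmatrix}0&\Phi^T\\-\Phi&0\end{pmatrix},\qquad A=\delta^{-1/2}(\mathbf 1_N^T,-\mathbf 1_m^T).
\]
Then $k=O(\varepsilon^{-2/3})$. Write a point with gap at most $\delta$ as $p=(\frac{1+a}2\bar x,\frac{1-a}2\bar w)$, with probability vectors $\bar x,\bar w$. For arbitrary probability vectors $x,w$, the choice $u=(x/2,w/2)$ in the gap gives
\[
\frac{a^2}{2\delta}+\frac14\big(w^T\Phi\bar x-\bar w^T\Phi x\big)-\frac{|a|}2\le\delta .
\]
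As $|a|/2-a^2/(2\delta)\le\delta/8$, we get $w^T\Phi\bar x-\bar w^T\Phi x\le\varepsilon$. Theorems~\ref{thm:det} and~\ref{thm:rand} give the costs.
\end{proof}

\section{Lower Bounds}\label{sec:low}

We finally show that the numbers of products in Theorems~\ref{thm:lasso}(ii) and~\ref{thm:nsp} are optimal up to logarithms. The algorithms below may be randomized and adaptive, and may do unlimited computation. They access $\Phi$ only by products, and must succeed with probability $2/3$ on every instance of the stated class.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ such that the following hold for all large $\kappa$ and $m$.
\begin{enumerate}
\item[(i)] Solving the problem of Theorem~\ref{thm:lasso} for all instances with $L^2R^2/\delta\le\kappa$ requires $c\kappa^{1/3}$ products in the worst case.
\item[(ii)] Consider matrices with $m$ rows, $N\le2m$ columns of norm at most one, singular values in $[1,\sqrt2]$, and the $(2s,1/2)$-NSP. Finding $\hat x$ with $\|\hat x-x^*\|_1\le\frac12\|x^*\|_1$ from $y=\Phi x^*$, for $s$-sparse $x^*$, requires $cm^{1/3}$ products in the worst case over $s$, $\Phi$ and $x^*$.
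\end{enumerate}
\end{theorem}

In (ii) we may take $\chi=\sqrt{2m}$, so $\Ot(m^{1/3})$ products suffice by Remark~\ref{rem:dct}. The proof adapts the Wishart argument of Braverman, Hazan, Simchowitz and Woodworth \cite{BHSW} to products from both sides; compare also \cite{WF}. Let $G$ be a $d\times d$ matrix with independent standard Gaussian entries, with $d$ even. Edelman \cite{Edelman} proved that
\begin{equation}\label{eq:edelman}
\lim_{d\to\infty}\Prob\big(\sigma_{\min}(G)\le t/\sqrt d\big)=1-e^{-t-t^2/2}\qquad(t>0).
\end{equation}

\begin{lemma}\label{lem:hidden}
Let $\cE=\{\sigma_{\min}(G)\le t/\sqrt d\}$, where $t$ is sufficiently small and $d\ge d_0(t)$. Let $\cA$ be an event determined by $d/2$ adaptive products with $G$ or $G^T$ and by randomness independent of $G$. Then $\Prob(\cA\mid\cE)\ge\frac23\Prob(\cA)$.
\end{lemma}
\begin{proof}
Whenever $Gv$ is requested, reveal $G^T(Gv)$ as well. Let $V$ be the span of the vectors multiplied by $G$, and $U$ the span of those multiplied by $G^T$. Then $GV\subset U$ and $\dim U\le d/2$. Reveal further products with $G^T$ until $\dim U=d/2$. Write $P_U$ for the orthogonal projection onto $U$. Each new product reveals at most one row or column of the still unseen block $P_{U^\perp}GP_{V^\perp}$. By rotation invariance and induction, this block is a standard Gaussian map $V^\perp\to U^\perp$, conditionally on everything revealed.

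The space $\mathcal N=\ker(P_UG)$ is determined by the revealed data. Almost surely $G$ is invertible, so $\dim\mathcal N=d/2$ and $\mathcal N\cap V=\{0\}$. For $x\in\mathcal N$ we have $Gx=P_{U^\perp}GP_{V^\perp}x$ and $\|x\|\ge\|P_{V^\perp}x\|$. Thus $\sigma_{\min}(G)\le\sigma_{\min}(G')$, where $G'$ is the restriction of the unseen block to $P_{V^\perp}\mathcal N$. Conditionally, $G'$ is a standard Gaussian matrix of order $d/2$. Therefore
$\Prob(\cE\cap\cA)\ge\Prob(\sigma_{\min}(G')\le t/\sqrt d)\,\Prob(\cA)$.
By \eqref{eq:edelman}, the first factor divided by $\Prob(\cE)$ tends to $1/\sqrt2>2/3$ as $d\to\infty$ and then $t\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $g\in\R^d$ be standard Gaussian and independent of $G$. By rotation invariance, $\|G^{-1}g\|$ and $\|G^{-T}g\|$ are distributed as $\|g\|/|\xi|$ for an independent standard normal $\xi$. So each is at most $\sqrt{C_0d}$ with probability $0.99$, for an absolute constant $C_0$. Also $\|G\|\le3\sqrt d$ with probability tending to one. We fix a small $t$ and let $d\to\infty$, so that $\Prob(\cE)$ stays bounded below. Suppose an algorithm uses fewer than $d/2$ products on the class in question. On other inputs we cut it off at that number.

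(i) Let $Q(x)=\frac12\|Gx\|^2-\ip gx$, $\varrho=100(C_0+3)$ and $t\le1/\varrho$. Choose $\lambda=0$, $R=\varrho d^{3/2}$, $\delta=d$, $L=4\sqrt d$, and
\[
\Phi=\binom G{\eta g^T},\qquad y=\binom0{1/\eta},\qquad\eta=\frac1{R\|g\|}.
\]
Then $L^2R^2/\delta=16\varrho^2d^3$. On the $\ell_1$-ball, $F-1/(2\eta^2)$ lies between $Q$ and $Q+\frac12$. Let $\hat x$ be the output. The event $\cA=\{Q(\hat x)\ge-C_0d\}$ is determined after one more product. Since $\min Q=-\frac12\|G^{-T}g\|^2$, it has probability at least $0.99$. Lemma~\ref{lem:hidden} gives $\Prob(\cA\mid\cE)\ge0.66$.

On $\cE$, choose a unit vector $v=v(G)$ with $\|Gv\|\le t/\sqrt d$. With conditional probability at least $0.99$ we have $|\ip gv|\ge0.01$. Then one of the feasible points $\pm\varrho dv$ has $Q\le-(C_0+2.5)d$, and a successful output has $Q(\hat x)<-C_0d$. So $\Prob(\cA\mid\cE)\le1/3+0.01+o(1)$, a contradiction. Taking $d$ proportional to $\kappa^{1/3}$ proves (i).

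(ii) By Kashin's theorem \cite{Kashin}, $\R^m$ has a subspace of dimension $\lfloor m/2\rfloor$ on which $\|z\|_1\ge c_0\sqrt m\|z\|$, with an absolute constant $c_0>0$. Let $O$ be an orthogonal $m\times m$ matrix whose first $d$ rows lie in this subspace. Put $s=d$ and
\[
\Phi=\left(\binom{G/(3\sqrt d)}0,\ O\right),\qquad x^*=\binom{G^{-1}g}0,\qquad y=\binom{g/(3\sqrt d)}0 .
\]
Suppose $\|G\|\le3\sqrt d$ and $\sigma_{\min}(G)\ge t/(100\sqrt d)$. The conditions on column norms and singular values then hold. A kernel vector has the form $\eta=(v,-O^T(a,0))$ with $a=Gv/(3\sqrt d)$. For $|I|\le2d$,
\[
\|\eta_I\|_1\le\big(300d^{3/2}/t+\sqrt{2d}\big)\|a\|,\qquad\|\eta\|_1\ge c_0\sqrt m\|a\| .
\]
If $d$ is a small enough multiple of $m^{1/3}$, depending on $t$, then $\|\eta_I\|_1\le\frac13\|\eta\|_1$. This is the $(2s,1/2)$-NSP. By \eqref{eq:edelman}, the instance lies in the class with probability at least $0.98$, both unconditionally and given $\cE$.

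Let $\cA=\{\|\hat x\|_1\le\frac32\sqrt{C_0}\,d\}$. Since $\|x^*\|_1\le\sqrt{C_0}\,d$ with probability $0.99$, we have $\Prob(\cA)\ge\frac23\cdot0.97$. Lemma~\ref{lem:hidden} gives $\Prob(\cA\mid\cE)\ge0.43$.

On $\cE$, choose a unit vector $u=u(G)$ with $\|G^Tu\|\le t/\sqrt d$. With conditional probability at least $0.99$ we have $|\ip ug|\ge0.01$, and hence $\|x^*\|\ge\sqrt d/(100t)$. The law of $G^{-1}g$ is rotation invariant, so $\|x^*\|_1\ge\frac12\sqrt d\|x^*\|$ with probability $1-o(1)$. For small $t$ this gives $\|x^*\|_1>3\sqrt{C_0}\,d$, and a successful output violates $\cA$. Thus $\Prob(\cA\mid\cE)\le1/3+0.03+o(1)$, again a contradiction.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:sample}}\label{app}

The matrix Bernstein inequality \cite[Theorem 1.4]{Tropp} states the following. If $X_j$ are independent centered symmetric $n_0\times n_0$ matrices with $\|X_j\|\le\beta$ and $\|\sum_j\mathbb EX_j^2\|\le\nu$, then $\Prob(\|\sum_jX_j\|\ge a)\le2n_0\exp\big(-\frac{a^2/2}{\nu+\beta a/3}\big)$.

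Put $w_j=F_1^{-1/2}v_j$ and $X_j=(\pi_j^{-1}\mathbf 1_{j\in J}-1)w_jw_j^T$. If $\pi_j=1$, then $X_j=0$. Otherwise $\|w_j\|^2\le\beta\pi_j$ because $F_1\succeq I$, so $\|X_j\|\le\beta$ and $\mathbb EX_j^2\preceq\beta w_jw_j^T$. Since $\sum_jw_jw_j^T\preceq I$, we may take $\nu=\beta$. The choice $a=1/2$ gives the claim. \qed

\end{document}
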